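\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[centering,vscale=0.72,hscale=0.7]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{ex}[equation]{Example}

\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\MIC}{MIC}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\fdeg}{fdeg}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ker}{Ker}

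\title[Cohomological boundedness via the Weyl algebra]{Cohomological boundedness for flat bundles via the Weyl algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper gives a short algebraic proof of the theorem of Hu and Teyssier which bounds the De Rham cohomology of a flat bundle on a surface by a quadratic polynomial in its rank and irregularity.
The proof applies in any dimension $n$.
Up to a constant, it bounds the cohomology by the rank plus the sum of the $n$-th powers of the generic slopes at infinity, and so establishes their cohomological boundedness conjecture.
It consists in counting sections with prescribed poles, and makes no use of turning points or of their resolution.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

This paper aims at an elementary proof that the De Rham cohomology of a flat bundle is controlled by its rank and its irregularity at infinity.

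Let $X$ be a smooth projective variety over a field $k$ of characteristic $0$.
Let $D$ be a reduced divisor of $X$ and put $U:=X\setminus D$.
Write $\Div(X,D)$ for the free abelian group on the components of $D$.
Given $R\in\Div(X,D)$ effective and $r\geq 0$, write $\MIC_r(X,D,R)$ for the category of flat bundles on $U$ of rank at most $r$ and irregularity at most $R$ (Definition~\ref{def_slopes}).
Esnault and Langer predicted that these bundles are parametrized by a space of finite type.
Hu and Teyssier observed that this would force their De Rham cohomology to be uniformly bounded, and they proved such a bound on surfaces \cite[Theorems 0.1 and 6.6]{HT}:

\begin{thm}[Hu--Teyssier]\label{surface_intro}
Assume that $X$ is a surface and that $D$ has normal crossings.
Then, one can find a quadratic polynomial $C:\Div(X,D)\oplus\bZ\to\bZ$, affine in the last variable, such that
$$
\dim H^*(U,\DR\cE)\leq C(R,r)
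$$
whenever $R$ is effective, $r\geq 0$ and $\cE$ lies in $\MIC_r(X,D,R)$.
\end{thm}

Their \textit{cohomological boundedness conjecture} \cite[Conjecture 2.5]{HT} is the same statement in dimension $n$, with $C$ of degree at most $n$.
Their proof for surfaces reduces to the Euler characteristic, computes it by the Kashiwara--Dubson formula, and estimates the contribution of the turning points.
This requires the Kedlaya--Mochizuki resolution of turning points, Kedlaya's irregularity $b$-divisor and the theory of nearby slopes.
More recently, Mochizuki showed in any dimension that flat bundles with bounded rank and irregularity form a bounded family, by means of wild harmonic bundles and of a uniform resolution of turning points.
He deduced a cohomological bound \cite[Corollary 1.4]{Moc}, whose dependence on the rank and the irregularity is not specified.
For $\ell$-adic local systems in positive characteristic, polynomial bounds in any dimension are proved in \cite{HT2}.

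We deduce Theorem~\ref{surface_intro}, and the conjecture as well, from the following estimate (Theorem~\ref{main}).
Here $s_i(Z,\cE)$, $1\leq i\leq \rk\cE$, are the generic slopes of $\cE$ along $Z$.

\begin{thm}\label{main_intro}
Assume that $X$ has dimension $n\geq 1$.
Then, there is an integer $c>0$ depending only on $(X,D)$ such that every flat bundle $\cE$ on $U$ satisfies
$$
\dim H^*(U,\DR\cE)\leq c\cdot\Big(\rk\cE+\sum_{Z\subset D}\sum_{i=1}^{\rk\cE}s_i(Z,\cE)^n\Big),
$$
where $Z$ runs over the irreducible components of $D$.
\end{thm}

If $\fdeg R$ is the sum of the coefficients of $R$, one may thus take $C(R,r)=c\cdot(r+(\fdeg R)^n)$.
The other results of \cite{HT}, on characteristic cycles, turning loci and Lefschetz theorems, are not reproved here.

Let us describe the method.
On an affine open set with \'etale coordinates, the sections of $\cE$ form a module $M$ over the Weyl algebra.
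If $M$ has a filtration $(M_j)$ compatible with that of the Weyl algebra, its De Rham cohomology is bounded in terms of the growth of $\dim M_j$.
We take for $M_j$ the sections whose formal component of slope $s$ has a pole of order at most $j(b+s)$ at each generic point at infinity, where $b$ depends only on the coordinates.
Counting polar parts order by order gives the required estimate for $\dim M_j$.
Turning points never appear because they have codimension at least $2$ in $X$, whereas poles are detected in codimension $1$.

Both tools are classical.
Filtering by the order of the pole and estimating the growth is Bernstein's method \cite{Ber}.
Proposition~\ref{weyl} is a quantitative form of his finiteness theorem for De Rham cohomology, and its proof follows the usual induction on the kernel and cokernel of a derivation \cite[Chapter 1]{Bj}.
A similar use of the multiplicity, to bound spaces of solutions, is made in \cite{AGM}.
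Chains of lattices growing at a rate given by the slopes go back to Deligne \cite{Del} and G\'erard--Levelt \cite{GL}, and were used in higher dimension, after resolving the turning points, by Esnault and Sabbah \cite{ES}.
What we add is the count of Proposition~\ref{count}, which is uniform in $\cE$ and needs these lattices at generic points only.

The paper is laid out as follows.
Section~\ref{prep} recalls the definition of slopes and irregularity.
Section~\ref{sec_weyl} bounds De Rham cohomology by the multiplicity of a filtration.
Section~\ref{sec_count} bounds the multiplicity by the slopes.
Section~\ref{sec_main} combines the two.

\section{Preparations on flat bundles}\label{prep}

\subsection{Base field and pairs}
Throughout, $k$ is a field of characteristic $0$, and $\dim$ means $\dim_k$ for vector spaces.
A \textit{projective pair} $(X,D)$ consists of a smooth projective variety $X$ over $k$ and a reduced divisor $D$.
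We take $X$ connected of dimension $n\geq 1$; the bounds for a disconnected $X$ follow by summing over its components.
We put $U:=X\setminus D$ and $K:=k(X)$.

\subsection{De Rham cohomology}
A \textit{flat bundle} on $U$ is a vector bundle $\cE$ with an integrable connection $\nabla$.
Its De Rham complex is $\DR\cE:=(\Omega^\bullet_U\otimes\cE,\nabla)$, and $\dim H^*(U,\DR\cE)$ is the sum of the dimensions of the hypercohomology groups.
As $U\to X$ is affine, these are also the De Rham cohomology groups on $X$ of the meromorphic extension of $\cE$, which is the language used in \cite[Conjecture 2.5]{HT}.

\subsection{Formal structure at a generic point}\label{formal}
Let $Z$ be a prime divisor of $X$.
Let $O\subset K$ be the local ring at its generic point, with uniformizer $t$ and residue field $\kappa$.
We identify its completion with $\kappa[[t]]$ as a $k$-algebra.
For a finite extension $L/\kappa$ and $m\geq 1$, put
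$$
K':=L((t^{1/m})),\qquad O':=L[[t^{1/m}]],\qquad \fm':=t^{1/m}O',
$$
and let $v$ be the valuation of $K'$ with $v(t)=1$.
A $k$-derivation $\xi$ of $K'$ is \textit{logarithmic} if $v(\xi f)\geq v(f)$ for all $f\in K'$.
A $k$-derivation $\xi$ of $K$ with $\xi(O)\subset tO$ extends to a logarithmic derivation of $K'$.
Indeed, it extends to $\kappa[[t]]$ by continuity, then to the \'etale extension $L[[t]]$, and $\xi(t^{1/m})/t^{1/m}=\xi(t)/(mt)$ lies in $O$.

Let $\cE$ be a flat bundle on $U$ and let $W$ be its fibre at the generic point of $X$.
Irregularity is defined through the Turrittin--Levelt decomposition \cite{Lev}; see \cite{And} for the setting of several variables.

\begin{thm}[Turrittin--Levelt]\label{TL}
For suitable $L$ and $m$, there are finitely many $\varphi_\alpha\in K'$ and finite free $O'$-submodules $\Lambda_\alpha$ of $W':=K'\otimes_KW$ such that $W'=\bigoplus_\alpha K'\Lambda_\alpha$ and
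$$
(\nabla_\xi-\xi(\varphi_\alpha))\Lambda_\alpha\subset\Lambda_\alpha
$$
for every logarithmic derivation $\xi$.
\end{thm}

\begin{rem}
This is no deeper than the theorem in one variable, and we recall why.
Put $\theta:=t\,d/dt$.
Levelt's Jordan decomposition of $\nabla_\theta$ reads $W'=\bigoplus_\alpha K'\otimes_LP_\alpha$, where $P_\alpha$ is the generalized kernel in $W'$ of an operator $T_\alpha=\nabla_\theta-\theta(\varphi_\alpha)-c_\alpha$ with $\varphi_\alpha\in K'$ and $c_\alpha\in L$.
Let $\delta$ be a $k$-derivation of $L$, acting on $K'$ coefficientwise.
By integrability, $[\nabla_\delta-\delta(\varphi_\alpha),T_\alpha]=-\delta(c_\alpha)$, which commutes with $T_\alpha$.
Hence $\nabla_\delta-\delta(\varphi_\alpha)$ preserves $P_\alpha$.
Every logarithmic derivation is an $O'$-linear combination of $\theta$ and of such $\delta$, so one can take $\Lambda_\alpha:=O'P_\alpha$.
\end{rem}

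\subsection{Slopes and irregularity}
The following notions are those of \cite[\S1 and Definition 2.1]{HT}.
They do not depend on the choices made above.

\begin{defin}\label{def_slopes}
Put $s_\alpha:=\max(0,-v(\varphi_\alpha))\in\frac1m\bZ$.
The \textit{generic slopes} $s_i(Z,\cE)$, $1\leq i\leq\rk\cE$, are the numbers $s_\alpha$, each repeated $\rk\Lambda_\alpha$ times.
Their sum is the \textit{generic irregularity} $\irr(Z,\cE)$.
The bundle $\cE$ lies in $\MIC_r(X,D,R)$ if
$$
\rk\cE\leq r\quad\text{and}\quad\sum_{Z\subset D}\irr(Z,\cE)\cdot Z\leq R.
$$
\end{defin}

\begin{rem}\label{zero_slopes}
If $Z$ is not a component of $D$, the slopes along $Z$ vanish.
Indeed, one can take a single $\alpha$, with $\varphi_\alpha=0$ and with $\Lambda_\alpha$ generated by the stalk of $\cE$ at the generic point of $Z$.
\end{rem}

\section{Multiplicity and De Rham cohomology}\label{sec_weyl}

\subsection{Filtered modules over the Weyl algebra}
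For $n\geq 0$, let $A_n=k\langle x_1,\dots,x_n,\partial_1,\dots,\partial_n\rangle$ be the Weyl algebra.
For a left $A_n$-module $M$, let $\DR M$ be the Koszul complex of $\partial_1,\dots,\partial_n$ acting on $M$, placed in degrees $0,\dots,n$.

\begin{defin}
A \textit{filtered $A_n$-module} is an $A_n$-module $M$ which is the union of finite dimensional subspaces $0=M_{-1}\subset M_0\subset M_1\subset\cdots$ such that $x_lM_j+\partial_lM_j\subset M_{j+1}$ for all $l$ and $j$.
Its \textit{multiplicity} is
$$
e_n(M):=\liminf_{j\to\infty}\frac{n!\,\dim M_j}{j^n}\in[0,\infty].
$$
\end{defin}

\subsection{Bounding cohomology by multiplicity}

\begin{prop}\label{weyl}
Let $M$ be a filtered $A_n$-module.
Then,
$$
\dim H^*(\DR M)\leq 3^n\, e_n(M).
$$
\end{prop}

\begin{proof}
For $n=0$, both sides equal $\dim M$.
Let $n\geq 1$ and put $x:=x_n$, $\partial:=\partial_n$.
Then $N:=\Ker(\partial:M\to M)$ and $Q:=M/\partial M$ are filtered $A_{n-1}$-modules, with $N_j:=N\cap M_j$ and $Q_j$ the image of $M_j$.
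The long exact sequence of Koszul cohomology
$$
\cdots\to H^p(\DR N)\to H^p(\DR M)\to H^{p-1}(\DR Q)\to\cdots
$$
gives $\dim H^*(\DR M)\leq\dim H^*(\DR(N\oplus Q))$.
By induction, it suffices to show that $e_{n-1}(N\oplus Q)\leq 3\,e_n(M)$.

On $N$ we have $\partial^ax^a=a!$, so $x^a$ is injective on $N$.
The operator $x\partial$ acts on $x^aN$ as the scalar $a$, so the sum of the spaces $x^aN$, $a\geq 0$, is direct.
Since $x^{j-a}N_a\subset M_j$, we get
\begin{equation}\label{ker}
\sum_{a=0}^j\dim N_a\leq\dim M_j.
\end{equation}
Next, $Q_a$ is a quotient of $M_a/\partial M_{a-1}$, whence
$$
\dim Q_a\leq\dim M_a-\dim M_{a-1}+\dim N_{a-1}.
$$
Summing over $a\leq j$ and using \eqref{ker} gives $\sum_{a=0}^j\dim Q_a\leq 2\dim M_j$.
Therefore
\begin{equation}\label{kercoker}
\sum_{a=0}^j\dim(N_a\oplus Q_a)\leq 3\dim M_j.
\end{equation}
If $\lambda<e_{n-1}(N\oplus Q)$, then $\dim(N_a\oplus Q_a)\geq\lambda a^{n-1}/(n-1)!$ for large $a$.
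The left-hand side of \eqref{kercoker} is then at least $\lambda j^n/n!+o(j^n)$.
Thus $\lambda\leq 3\,e_n(M)$, as required.
\end{proof}

\section{Generic slopes and multiplicity}\label{sec_count}

\subsection{Charts}\label{charts}
Let $(X,D)$ be a projective pair of dimension $n$.
A \textit{chart} is a non-empty affine open set $V\subset U$ with functions $x_1,\dots,x_n\in\cO(V)$ whose differentials form a basis of $\Omega^1_V$.
Fix a chart, and let $\partial_1,\dots,\partial_n$ be the dual vector fields.
Let $B$ be the sum of the prime divisors of $X$ which do not meet $V$.
Below, $Z$ runs over the components of $B$, and the notation of \S\ref{formal} refers to $Z$.

We choose two constants, \textit{before any flat bundle is given}.
The first is an integer $b\geq 1$ such that for every $Z$ and every $l$,
\begin{equation}\label{def_b}
t^bx_l\in O\quad\text{and}\quad t^b\partial_l(O)\subset tO.
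\end{equation}
It exists because $x_l$ and $\partial_l$ are rational sections of $\cO_X$ and of the tangent bundle.
The second is a number $c_0>0$ such that for every $Z$ and every integer $a\geq 1$,
\begin{equation}\label{def_c}
\dim H^0(Z,\cO_X(aB)|_Z)\leq c_0\,a^{n-1}.
\end{equation}
It exists because $\cO_X(B)|_Z$ embeds in a very ample line bundle on $Z$, whose Hilbert polynomial has degree $n-1$.

Now let $\cE$ be a flat bundle of rank $\rho$ on $U$, with generic fibre $W$.
The operators $x_l$ and $\nabla_{\partial_l}$ make $M:=\Gamma(V,\cE)$ an $A_n$-module.
Since $V$ is affine,
\begin{equation}\label{affine}
H^*(V,\DR\cE)=H^*(\DR M).
\end{equation}
Choose $\rho$ sections of $\cE^\vee$ over $V$ which form a basis at the generic point.
They identify $W$ with $K^\rho$, and $M$ with a subspace of $\cO(V)^\rho$.
As $X$ is normal, we obtain
\begin{equation}\label{embed}
M\subset\bigcup_{a\geq 0}H^0(X,\cO_X(aB))^\rho.
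\end{equation}
No compatibility between this embedding and $\nabla$ is required.

\subsection{Filtration along a divisor}
Fix $Z$ and apply Theorem~\ref{TL}.
For $\xi$ logarithmic and $q\in\frac1m\bZ$, we have $\xi(t^q)\in t^qO'$.
The Leibniz rule thus gives
\begin{equation}\label{leibniz}
(\nabla_\xi-\xi(\varphi_\alpha))(t^q\Lambda_\alpha)\subset t^q\Lambda_\alpha.
\end{equation}
In particular, we may multiply the $\Lambda_\alpha$ by a power of $t$ and assume that $\Lambda_\alpha\subset (O')^\rho$ inside $W'=(K')^\rho$.
For $j\geq 0$, put
$$
F_j^Z:=\bigoplus_\alpha t^{-j(b+s_\alpha)}\Lambda_\alpha.
$$
Since $b\geq 1$, this is an increasing filtration with union $W'$.

\begin{lem}\label{stable}
The operators $x_l$ and $\nabla_{\partial_l}$ send $F_j^Z$ into $F_{j+1}^Z$.
\end{lem}

\begin{proof}
For $x_l$, this is immediate from \eqref{def_b}.
By \eqref{def_b} again, $\xi:=t^b\partial_l$ is logarithmic, so $\xi(\varphi_\alpha)\in t^{-s_\alpha}O'$.
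By \eqref{leibniz}, the operator $\nabla_{\partial_l}=t^{-b}\nabla_\xi$ thus sends $t^q\Lambda_\alpha$ into $t^{q-b-s_\alpha}\Lambda_\alpha$.
\end{proof}

The next lemma says that only the summands with $j(b+s_\alpha)\geq a$ can produce a pole of order $a$.

\begin{lem}\label{leading}
Let $j\geq 0$ and $a\geq 1$ be integers.
Then, there is a subset $J(Z,j,a)$ of $\{1,\dots,\rho\}$, of cardinality
$$
\#\{\,i : j(b+s_i(Z,\cE))\geq a\,\},
$$
with the following property.
If $w=(w_1,\dots,w_\rho)\in F_j^Z$ satisfies $v(w_i)\geq-a$ for all $i$ and $v(w_i)>-a$ for all $i\in J(Z,j,a)$, then $v(w_i)>-a$ for all $i$.
\end{lem}

\begin{proof}
Let $P\subset (K')^\rho$ be the sum of the $K'\Lambda_\alpha$ with $j(b+s_\alpha)\geq a$.
Its dimension $d$ over $K'$ is the cardinality in the statement.
The module $P\cap(O')^\rho$ is saturated in $(O')^\rho$, hence is a direct summand of rank $d$.
Its reduction modulo $\fm'$ is thus a $d$-dimensional $L$-subspace $\overline P$ of $L^\rho$.
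Choose $J=J(Z,j,a)$ with $d$ elements so that the projection $L^\rho\to L^J$ is injective on $\overline P$.

For the remaining $\alpha$, the exponent $a-j(b+s_\alpha)$ is positive, and $\Lambda_\alpha\subset(O')^\rho$.
Hence
$$
t^aF_j^Z\subset P+\fm'(O')^\rho.
$$
For $w$ as in the statement, $t^aw$ lies in $(O')^\rho$, so its reduction modulo $\fm'$ lies in $\overline P$.
This reduction has zero image in $L^J$, and therefore vanishes.
\end{proof}

\subsection{Boundedness of the multiplicity}
Put
$$
M_j:=\{\,w\in M : w\in F_j^Z\text{ for every component $Z$ of $B$}\,\}.
$$

\begin{prop}\label{count}
For every $j\geq 0$, we have
$$
\dim M_j\leq\rho\cdot\dim H^0(X,\cO_X)+c_0\,j^n\sum_{Z\subset B}\sum_{i=1}^\rho(b+s_i(Z,\cE))^n.
$$
\end{prop}

\begin{proof}
Put $S_a:=M_j\cap H^0(X,\cO_X(aB))^\rho$.
By \eqref{embed}, the space $M_j$ is the increasing union of the $S_a$, and $\dim S_0\leq\rho\cdot\dim H^0(X,\cO_X)$.
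For $a\geq 1$, restricting to each $Z$ the coordinates indexed by $J(Z,j,a)$ defines a linear map
$$
S_a\longrightarrow\bigoplus_{Z\subset B}H^0(Z,\cO_X(aB)|_Z)^{J(Z,j,a)}.
$$
If $w$ is in its kernel, Lemma~\ref{leading} shows that all coordinates of $w$ have poles of order at most $a-1$ along every $Z$.
That is, $w\in S_{a-1}$.
By \eqref{def_c}, we deduce
$$
\dim S_a/S_{a-1}\leq c_0\,a^{n-1}\cdot\#\{\,(Z,i) : j(b+s_i(Z,\cE))\geq a\,\}.
$$
Now sum over $a\geq 1$.
A pair $(Z,i)$ contributes $c_0\sum_{1\leq a\leq y}a^{n-1}$ with $y=j(b+s_i(Z,\cE))$, and this is at most $c_0\,y^n$.
\end{proof}

\begin{cor}\label{chart_bound}
Let $V$ be a chart, with $B$, $b$ and $c_0$ as in \S\ref{charts}.
Then, every flat bundle $\cE$ on $U$ satisfies
$$
\dim H^*(V,\DR\cE)\leq 3^n\,n!\,c_0\sum_{Z\subset B}\sum_{i=1}^{\rk\cE}(b+s_i(Z,\cE))^n.
$$
\end{cor}

\begin{proof}
The $M_j$ exhaust $M$ because $B$ has finitely many components.
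By Lemma~\ref{stable} and Proposition~\ref{count}, they make $M$ a filtered $A_n$-module with
$$
e_n(M)\leq n!\,c_0\sum_{Z,i}(b+s_i(Z,\cE))^n.
$$
Apply Proposition~\ref{weyl} and \eqref{affine}.
\end{proof}

\section{Cohomological boundedness}\label{sec_main}

\subsection{Boundedness in terms of the slopes}

\begin{thm}\label{main}
Let $(X,D)$ be a projective pair of dimension $n\geq 1$ over $k$.
Then, there is an integer $c>0$ such that every flat bundle $\cE$ on $U=X\setminus D$ satisfies
$$
\dim H^*(U,\DR\cE)\leq c\cdot\Big(\rk\cE+\sum_{Z\subset D}\sum_{i=1}^{\rk\cE}s_i(Z,\cE)^n\Big).
$$
\end{thm}

\begin{proof}
Since $U$ is smooth, it is covered by finitely many charts $V_1,\dots,V_p$, which we fix independently of $\cE$.
For $\emptyset\neq I\subset\{1,\dots,p\}$, the intersection $V_I:=\bigcap_{i\in I}V_i$ is affine, and is a chart for the coordinates of any $V_i$ with $i\in I$.
The \v{C}ech spectral sequence gives
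$$
\dim H^*(U,\DR\cE)\leq\sum_I\dim H^*(V_I,\DR\cE).
$$
Apply Corollary~\ref{chart_bound} to each $V_I$.
We have $(b+s)^n\leq 2^n(b^n+s^n)$ for $s\geq 0$, and the slopes along a prime divisor not contained in $D$ vanish by Remark~\ref{zero_slopes}.
As the data $B$, $b$, $c_0$ attached to $V_I$ do not depend on $\cE$, each of the finitely many terms has a bound of the required form.
\end{proof}

\subsection{Boundedness in terms of the irregularity}

\begin{cor}\label{conj}
Let $(X,D)$ and $c$ be as in Theorem~\ref{main}.
Let $R\in\Div(X,D)$ be effective and let $r\geq 0$.
Then, every $\cE$ in $\MIC_r(X,D,R)$ satisfies
$$
\dim H^*(U,\DR\cE)\leq c\cdot\big(r+(\fdeg R)^n\big).
$$
\end{cor}

\begin{proof}
The slopes are non-negative, so
\[
\sum_{Z,i}s_i(Z,\cE)^n\leq\Big(\sum_{Z,i}s_i(Z,\cE)\Big)^n=\Big(\sum_Z\irr(Z,\cE)\Big)^n\leq(\fdeg R)^n.\qedhere
\]
\end{proof}

The map $\fdeg:\Div(X,D)\to\bZ$ is linear.
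The bound of Corollary~\ref{conj} is thus a polynomial on $\Div(X,D)\oplus\bZ$ with integer coefficients, of degree at most $n$ and affine in $r$.
This proves \cite[Conjecture 2.5]{HT}, and the case $n=2$ is Theorem~\ref{surface_intro}.

\begin{ex}
Neither the linear term in the rank nor the exponent $n$ can be improved.
Take $U=\mathbb A^n\subset\mathbb P^n$ and integers $s_1,\dots,s_\rho\geq 0$.
Let $\cE$ be the direct sum of the connections $(\cO_U,d+df_i)$, where $f_i=x_1^{s_i}+\cdots+x_n^{s_i}$.
Its generic slopes at infinity are the $s_i$, and the K\"unneth formula gives
$$
\dim H^*(U,\DR\cE)=\sum_{i=1}^\rho|s_i-1|^n.
$$
\end{ex}

\end{document}
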